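\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\dv}{\operatorname{div}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Quintic waves on black hole backgrounds]
{Global Strichartz Estimates and Large Data Scattering\\
for Quintic Waves on Black Hole Backgrounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Our goal is to prove global space-time bounds, and scattering, for large
finite energy solutions of the defocusing energy-critical wave equation
outside a black hole. The problem is
\begin{equation}\label{nlw}
\begin{cases}
\Box_g u=u^5\,,\quad (t,x)\in\R_+\times\Omega\,,\\
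u[0]\in\cH=\dot H^1(\Omega)\times L^2(\Omega)\,,
\end{cases}
\end{equation}
where $u$ is real and $u[t]=(u(t),\partial_tu(t))$. The metric $g$ is the
Kerr metric with mass $1$ and angular momentum $|a|<1$, so that $a=0$ gives
the Schwarzschild metric. Set
$$
\Delta=r^2-2r+a^2,\quad \varpi=r^2+a^2,\quad
\rho^2=r^2+a^2\cos^2\theta,\quad z=\Delta/\varpi^2 .
$$
In Boyer--Lindquist coordinates $(t_B,r,\theta,\phi_B)$,
\begin{equation}\label{metric}
\begin{gathered}
\rho^2g^{-1}(du,du)=\Delta u_r^2-z^{-1}(Yu)^2+|Du|^2,\\
Y=\partial_t+\frac a\varpi\,\partial_\phi\,,\qquad
|Du|^2=u_\theta^2+\Bigl(a\sin\theta\,u_t+\frac{u_\phi}{\sin\theta}\Bigr)^2 .
\end{gathered}
\end{equation}
The horizon lies at $r_+=1+\sqrt{1-a^2}$. We use coordinates that are regular
across the future horizon,
$$
dt=dt_B+\chi(r)\bigl(\varpi/\Delta-1\bigr)\,dr\,,\qquad
d\phi=d\phi_B+\chi(r)(a/\Delta)\,dr\,.
$$
Here $0\le\chi\le1$, $\chi=1$ near $r_+$, and $t=t_B$, $\phi=\phi_B$ for
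$r\ge r_1$, with $r_1$ close to $r_+$. The slices $t=\mathrm{const}$ are
spacelike. We let $x\in\R^3$ have polar coordinates $(r,\theta,\phi)$, and put
$\Omega=\{|x|>r_+\}$. No boundary condition is needed, since signals cross
$r=r_+$ only inwards.

The method comes from Smith and Sogge \cite{SS}. They obtained global
Strichartz estimates outside nontrapping obstacles by applying a local estimate
on each unit time interval, summing by means of local energy decay, and using a
known global estimate near infinity. Burq \cite{Bu} observed that it is enough
for the local energy to be square integrable in time. We run this argument
twice, first for the linear equation and then for \eqref{nlw} itself, with
large data versions of both the local estimate and the decay. A black hole
traps light, and where it does we control only the radial derivative. What
saves the argument is that a single small derivative makes the $L^6$ norm small.

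Call $(p,q)$ admissible if $\frac1p+\frac3q=\frac12$ and $2<p\le\infty$. We
write $S=L^5_tL^{10}_x$ and $\partial=\nabla_{t,x}$, and reserve $u_r$ for the
Boyer--Lindquist derivative. Three known linear estimates will be used. The
first is due to Dafermos, Rodnianski and Shlapentokh-Rothman
\cite[Theorem 3.1]{DRS}; for small $a$ see also \cite{TT}.

\medskip\noindent{\bf Local energy decay.}
{\it There is a compact interval $\cT\subset(r_+,\infty)$ such that solutions
of $\Box_gu=0$ satisfy
\begin{equation}\label{led}
\sup_{t\ge0}\|u[t]\|_\cH^2+\int_0^\infty\!\!\int_\Omega
\Bigl(\frac{u^2}{r^4}+\one_{r\notin\cT}\frac{|\partial u|^2}{r^2}
+\one_{r\in\cT}\,u_r^2\Bigr)dx\,dt\le C\|u[0]\|_\cH^2\,.
\end{equation}
Given $\delta>0$, for all sufficiently small $|a|$ one may take
$\cT=[3-\delta,3+\delta]$, with $C$ independent of $a$.}
\medskip

We fix $r_1\le2.2$ to the left of $\cT$, and take $\chi$ independent of $a$
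when $a$ is small. Next fix a large $R_0$, and let $\tilde g$ be the metric on
$\R^{1+3}$ obtained by using a cutoff to join the Minkowski metric in
$r\le R_0/2$ to $g$ in $r\ge R_0$. It is a small long range perturbation of the
Minkowski metric, so the results of Metcalfe and Tataru \cite{MT} apply.

\medskip\noindent{\bf Global Strichartz estimates near infinity.}
{\it If $\Box_{\tilde g}u=F_1+F_2$ on $\R_+\times\R^3$, with $F_2$ supported in
$r\le2R_0$, then for admissible $(p,q)$}
\begin{equation}\label{far}
\|u\|_{L^p_tL^q_x}+\sup_t\|u[t]\|_{\dot H^1\times L^2}\le
C\bigl(\|u[0]\|_{\dot H^1\times L^2}+\|F_1\|_{L^1_tL^2_x}+\|F_2\|_{L^2_{t,x}}\bigr).
\end{equation}

A set of Lorentz metrics $h$ on $\R^{1+3}$ will be called bounded if $h$ and
$h^{-1}$ are bounded in every $C^k$ and the slices $t=\mathrm{const}$ are
uniformly spacelike. For the next estimate see \cite{MSS,Ta}.

\medskip\noindent{\bf Local Strichartz estimates.}
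{\it For $h$ in a bounded set, $|I|\le2$, $t_0\in I$ and admissible $(p,q)$,}
\begin{equation}\label{loc}
\|u\|_{L^p_tL^q_x(I\times\R^3)}+\sup_I\|u[t]\|_{H^1\times L^2}\le
C\bigl(\|u[t_0]\|_{H^1\times L^2}+\|\Box_hu\|_{L^1_tL^2_x}\bigr).
\end{equation}

Our main result is the following.

\begin{theorem}\label{main}
Let $|a|<1$ and $A<\infty$. There are $\varepsilon_1(A)>0$ and
$\varepsilon_2(A,a)>0$ with the following property. Suppose that
$\|u[0]\|_\cH\le A$, and that either
\begin{enumerate}
\item[(i)] $|a|\le\varepsilon_1$, or
\item[(ii)] $u[0]$ is within distance $\varepsilon_2$ in $\cH$ of data
independent of $\phi$.
\end{enumerate}
Then \eqref{nlw} has a unique solution with $u[\,\cdot\,]\in C(\R_+;\cH)$ and
$u\in S$. For admissible $(p,q)$,
\begin{equation}\label{bound}
\|u\|_{L^p_tL^q_x(\R_+\times\Omega)}+\sup_{t\ge0}\|u[t]\|_\cH\le C(A,a,p)\,.
\end{equation}
Moreover $u$ scatters: there is a finite energy solution of
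$\Box_{\tilde g}u_+=0$ such that $\|u[t]-u_+[t]\|_\cH\to0$ as $t\to\infty$.
\end{theorem}

Thus every finite energy solution on the Schwarzschild background scatters,
with no assumption of symmetry, smallness or decay. On every subextremal Kerr
background the same is true of all axisymmetric solutions, of their small
perturbations, and of all small solutions. The linear estimate behind this
needs no symmetry.

\begin{theorem}\label{linear}
Let $|a|<1$, and let $(p,q)$ be admissible. If $\Box_gu=F$, then
$$
\|u\|_{L^p_tL^q_x(\R_+\times\Omega)}+\sup_{t\ge0}\|u[t]\|_\cH\le
C\bigl(\|u[0]\|_\cH+\|F\|_{L^1_tL^2_x(\R_+\times\Omega)}\bigr).
$$
The constant is uniform for $a$ near $0$.
\end{theorem}

On Minkowski space, global existence for the quintic equation is due to
Grillakis \cite{G} and Shatah--Struwe \cite{ShS}, and decay and scattering to
Bahouri--Shatah \cite{BS} and Bahouri--G\'erard \cite{BG}. Looi and Tohaneanu
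\cite{LT} treated small perturbations of the flat metric. Large data scattering
in the presence of a trapped ray was obtained only recently, by Lafontaine and
Laurent \cite{LL}, outside two convex obstacles.

Strichartz estimates on the Schwarzschild background were proved by Marzuola,
Metcalfe, Tataru and Tohaneanu \cite{MMTT}, and for $|a|\ll1$ by Tohaneanu
\cite{To}. These give \eqref{bound} for small data and small $a$. For large
data, Blue and Soffer \cite{BlS} proved a weighted space-time integral estimate
for a defocusing equation on the Schwarzschild manifold. To our knowledge
\eqref{bound} was open for large data even when $a=0$, and Theorem \ref{linear}
was open outside the slowly rotating range. We do not settle the case of
arbitrary large data for a fixed $a\ne0$. There superradiance leaves no
positive conserved energy, and we do not know whether the energy stays bounded.

We close with some conventions. The space $\dot H^1(\Omega)$ consists of
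restrictions of elements of $\dot H^1(\R^3)$, normed by
$\|\nabla f\|_{L^2(\Omega)}$. Hardy's inequality holds in it, and smooth data
of bounded support are dense in $\cH$. To apply local results near the horizon,
we extend $g$ to a smooth stationary metric on $\R^{1+3}$ with spacelike
slices, and extend the data. This does not affect the solution in
$\R_+\times\Omega$. The volume form of $g$ is $\rho^2\,dt\,dr\,d\omega$, where
$\omega\in S^2$. Other masses reduce to mass $1$ by scaling.

\section{Global Strichartz estimates for the linear equation}

This section contains the proof of Theorem \ref{linear}. We begin with the
summation argument of \cite{SS,Bu}. Set
$$
\|v\|_{N(I)}=\|v\|_{H^1(I\times\Omega)}+\|\Box_gv\|_{L^2(I\times\Omega)}\,.
$$

\begin{lemma}\label{sum}
Let $v$ be supported in $r\le2R_0$, and let $(p,q)$ be admissible. Then
$$
\|v\|_{L^p_tL^q_x([j,j+1]\times\Omega)}+\sup_{[j,j+1]}\|v[t]\|_\cH
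\le C\|v\|_{N([j-1,j+1])}\,,
$$
and hence $\|v\|_{L^p_tL^q_x([1,\infty)\times\Omega)}\le C\|v\|_{N(\R_+)}$.
\end{lemma}

\begin{proof}
Choose $t_0\in[j-1,j]$ at which $\|v[t_0]\|_{H^1\times L^2}$ is at most its
average over this interval, and apply \eqref{loc}. The right hand sides are
square summable in $j$, and $p\ge2$.
\end{proof}

The next lemma shows that a derivative which is small on average is small at
each time. It will be used for both equations.

\begin{lemma}\label{one}
Let $h$ lie in a bounded set, let $I=[t_0-\delta,t_0]$ with $\delta\le1$, and
assume $\sup_I\|u[t]\|_{H^1\times L^2}\le A$. Suppose that either
$\Box_hu=F$ with $\|F\|_{L^2(I\times\R^3)}\le A$, or $\Box_hu=u^5$ with
$\|u\|_{S(I)}\le A$. Let $Z$ be the identity, or a vector field on $\R^3$ whose
coefficients are bounded with all derivatives. Let $B\subset\R^3$ be open, and
let $B^-$ be the causal past of $\{t_0\}\times B$ in $I\times\R^3$. Then
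$$
\|Zu(t_0)\|_{L^2(B)}\le C(A)\bigl(\delta^{1/2}+\delta^{-1/2}\|Zu\|_{L^2(B^-)}\bigr).
$$
\end{lemma}

\begin{proof}
Let $L=\Box_h/h^{00}$. Put $V=0$ in the first case and $V=5u^4/h^{00}$ in the
second. Then $(L-V)Zu=G$, where $\|G\|_{L^1_tH^{-1}_x}\le C(A)\delta^{1/2}$.
Indeed, $[L,Z]$ contains no $\partial_t^2$, and $u^5$ is bounded in
$L^{6/5}_x\subset H^{-1}_x$.

Given $f\in L^2(B)$ of norm $1$, solve $(L^*-V)\psi=0$ with $\psi[t_0]=(0,f)$.
Since $V$ is bounded in $L^{5/4}_tL^{5/2}_x$, we may apply \eqref{loc} on
$C(A)$ subintervals to get
$$
\|\psi\|_{S(I)}+\sup_I\|\psi[t]\|_{H^1\times L^2}\le C(A)\,,\qquad
\sup_I\|\psi(t)\|_{L^2}\le C(A)\,\delta\,.
$$
Also $\psi$ vanishes off $B^-$. Take $\zeta(t)$ equal to $1$ near $t_0$ and to
$0$ near $t_0-\delta$, with $\zeta^{(k)}=O(\delta^{-k})$. Green's formula gives
$$
\int Zu(t_0)\,f\,dx=\iint\bigl(Zu\cdot[L^*,\zeta]\psi-\zeta\psi\,G\bigr)\,dx\,dt\,.
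$$
This is justified by smooth approximation of $\psi$, because $V\psi\in
L^1_tL^2_x$ and $VZu\in L^{5/4}_tL^{10/9}_x=S'$. Since
$\|[L^*,\zeta]\psi\|_{L^2_{t,x}}\le C(A)\delta^{-1/2}$, the lemma follows.
\end{proof}

Rescaling each variable separately in Sobolev's inequality gives
$\|f\|_6^3\le C\prod_i\|\partial_if\|_2$. Using polar coordinates and
reflection in $r$, we deduce that on a spherical shell $B$
\begin{equation}\label{sob}
\|f\|_{L^6(B)}^3\le C\,\|f\|_{H^1(B)}^2\sum_Z\|Zf\|_{L^2(B)}\,.
\end{equation}
Here $Z$ runs over the identity and $x\cdot\nabla_x$, or else over the identity
and the three rotation fields.

Near the trapped set the solution need not belong to $N$. We shall split it
into pieces which do, and whose radial derivatives decrease geometrically. The
required estimate is one dimensional. Refinements of local energy decay through
the radial equation go back to \cite{MMTT,To}.

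\begin{lemma}\label{ode}
Let $J$ be a bounded open interval and $\beta\in C_c^\infty(J)$. Let $W$ range
over a compact set of real functions in $C^3(\bar J)$, each satisfying $W''>0$
wherever $W=W'=0$. If $v''+\lambda^2Wv=0$ on $J$ and $\lambda\ge1$, then $\beta
v$ is a finite sum $\sum_{k\ge0}v_k$, with $v_k$ supported in
$\operatorname{supp}\beta$ and
$$
\lambda\|v_k\|_2+\|v_k''+\lambda^2Wv_k\|_2+2^k\|v_k'\|_2\le C\|v\|_{H^1(J)}\,.
$$
Each $v_k$ is the product of $v$ and a cutoff depending measurably on
$(W,\lambda)$.
\end{lemma}

\begin{proof}
Normalize $\|v\|_{H^1}=1$. We have
\begin{equation}\label{ids}
(\operatorname{Re}v'\bar v)'=|v'|^2-\lambda^2W|v|^2,\qquad
\bigl(|v'|^2+\lambda^2W|v|^2\bigr)'=\lambda^2W'|v|^2 .
\end{equation}
The first identity bounds $\lambda^2\int\psi W|v|^2$ for $\psi\in C^1_c(J)$.
The second then bounds $\lambda^2\int\psi W'|v|^2$ for $\psi\in C^2_c(J)$.
Consequently, on a fixed neighborhood $J'$ of $\operatorname{supp}\beta$,
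\begin{equation}\label{away}
\lambda^2\int_{J'}(W^2+W'^2)|v|^2\le C\,.
\end{equation}

By compactness there are small constants $c,d>0$ such that each point of
$\operatorname{supp}\beta$ with $|W|+|W'|\le c$ lies within $d/2$ of a critical
point of $W$, whose $4d$-neighborhood is contained in $J'$ and carries the
bound $W''\ge c$. These critical points are $4d$-separated. By \eqref{away},
the part of $\beta v$ away from them can be put into $v_0$. It remains to treat
the $d$-neighborhood of one such point, say $y=0$.

Let $\sigma^2=|W(0)|+\lambda^{-1}$. If $\sigma\ge d$, then either $\lambda\le
C$ or $W^2+W'^2$ is bounded below on this neighborhood, and this part also goes
into $v_0$. So assume $\sigma<d$. Write $W=W(0)+P$, so that $P\approx y^2$ and
$yP'=(2+O(y))P$, and set
$$
M(s)=\int_{-s}^s\bigl(|v'|^2+\lambda^2P|v|^2\bigr)\,dy\,.
$$
By \eqref{away}, $M(4d)\le C$. By \eqref{ids},
$$
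\bigl(y(|v'|^2+\lambda^2W|v|^2)+\operatorname{Re}v'\bar v\bigr)'
=2|v'|^2+\lambda^2yP'|v|^2 .
$$
Integration over $(-s,s)$ gives $(2-Cs)M(s)\le s(1+C\sigma^2s^{-2})M'(s)$. Thus
$M'/M\ge2s^{-1}-C-C\sigma^2s^{-3}$, and so
\begin{equation}\label{M}
M(s)\le Cs^2,\qquad \sigma\le s\le4d\,.
\end{equation}

Let $\zeta$ be a cutoff at scale $\sigma$, equal to $1$ for $|y|\le\sigma$ and
supported in $|y|\le2\sigma$. On the support of $\zeta'$ we have $\lambda
y^2\ge1$. The first identity in \eqref{ids} therefore gives
$\lambda^2|W(0)|\int\zeta|v|^2\le CM(2\sigma)$. Likewise
$\lambda\int\zeta|v|^2=-\lambda\int y(\zeta|v|^2)'\le CM(2\sigma)$. Adding
these, we obtain $\lambda^2\int_{|y|\le\sigma}|v|^2\le C$.

Now use a partition of unity adapted to the sets $|y|\approx s=2^{-k}d$ with
$s\ge\sigma$, the last set being $|y|\le C\sigma$. On each of them
$\lambda\|v\|_2\le C$ and $\|v'\|_2\le Cs$. Since $\lambda s^2\ge1$, the
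corresponding piece satisfies
$$
\|v_k'\|_2\le C\bigl(s+(\lambda s)^{-1}\bigr)\le Cs\,,\qquad
\|v_k''+\lambda^2Wv_k\|_2\le C\bigl(1+(\lambda s^2)^{-1}\bigr)\le C\,.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
By Duhamel's principle and density we may assume that $F=0$, and that the data
are smooth, of bounded support and of norm $1$. The energy bound is part of
\eqref{led}. Fix $\chi_0(r)$ equal to $1$ for $r\le R_0$ and to $0$ for
$r\ge2R_0$. By \eqref{led}, $[\Box_g,\chi_0]u$ is bounded in $L^2_{t,x}$, so
\eqref{far} applies to $(1-\chi_0)u$. For $t\le1$, \eqref{loc} applies to
$\chi_0u$. Choose an open interval $J\supset\cT$ with $\bar
J\subset(r_1,R_0)$, and $\beta\in C_c^\infty(J)$ equal to $1$ near $\cT$. Lemma
\ref{sum} and \eqref{led} handle $(\chi_0-\beta)u$. We are left with $\beta u$.

We first extend $u$ to negative times in the region $r\in J$. Split the data
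into a part supported in $r>r_1$ and a part supported to the left of $J$. For
the first part, use the isometry $(t_B,\phi_B)\mapsto(-t_B,-\phi_B)$ and solve
forward again. For the second, extend the solution by zero. We obtain a
solution on $\R\times J\times S^2$ with $\|u\|_{L^2}+\|u_r\|_{L^2}\le C$.

Now apply Carter's separation of variables. Take the Fourier transform in $t$,
and expand in orthonormal joint eigenfunctions of $\partial_\phi$ and the
angular operator. On modes $e^{-i\tau t+im\phi}$ that operator is
$$
-\frac1{\sin\theta}\,\partial_\theta\sin\theta\,\partial_\theta
+\Bigl(\frac m{\sin\theta}-a\tau\sin\theta\Bigr)^2 .
$$
Its eigenvalues $\mu\ge0$ satisfy $\sqrt\mu\ge|m|-|\tau|$. Let
$\lambda^2=1+\tau^2+m^2+\mu$. The $L^2$ norm of the $t$ and $\omega$
derivatives of a function is controlled by that of $\lambda$ times its
coefficients. In the variable $y=\int dr/\Delta$, each coefficient $v$ of $u$
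solves
$$
v_{yy}+\lambda^2Wv=0\,,\qquad \lambda^2W=(\varpi\tau-am)^2-\mu\Delta\,.
$$
If $\lambda\le2$ we take $v_0=\beta v$. Otherwise
$(\tau/\lambda,m/\lambda,\mu/\lambda^2)$ lies in a compact set of nonzero real
triples obeying $\sqrt\mu\ge|m|-|\tau|$.

We check the hypothesis of Lemma \ref{ode} on that set. Suppose that $W=W_r=0$
at some point. If $\mu>0$, eliminating $\tau$ and $m$ gives
$$
\lambda^2W_{rr}=2\mu\Bigl(\frac{r-1}r+\frac{(r-1)^2}\Delta-1\Bigr)>0\,,
$$
since $\Delta<(r-1)^2$. If $\mu=0$, then $\tau\ne0$ and
$\lambda^2W_{rr}=8r^2\tau^2>0$. So the lemma applies, and it does so uniformly
for $a$ near $0$. By Plancherel's theorem and Poincar\'e's inequality in $r$,
we get $\beta u=\sum_{k\ge0}u_k$ in $L^2$, where
$$
\|u_k\|_{N(\R)}\le C\,,\qquad
\|u_k\|_{L^2_{t,x}}+\|\partial_ru_k\|_{L^2_{t,x}}\le C\,2^{-k}.
$$

By Lemma \ref{sum}, the $u_k$ are bounded in energy and in every admissible
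norm. Lemma \ref{one} with $\delta=2^{-k}$, followed by \eqref{sob}, gives
$\|u_k\|_{L^\infty_tL^6_x}\le C2^{-k/6}$. Interpolating with an admissible pair
whose time exponent lies between $2$ and $p$, we find
$\|u_k\|_{L^p_tL^q_x}\le C2^{-ck}$ with $c=c(p)>0$. Summing over $k$ completes
the proof.
\end{proof}

\section{Local energy decay for the quintic equation}

In this section $u$ is a smooth solution of \eqref{nlw} with data of bounded
support. We estimate the energy $E(t)=\int_\Omega(|\partial u|^2+u^6)\,dx$ and
the space-time integral of
$$
b=\one_{r\le2R_0}|x\cdot\nabla_xu|^2+\one_{r\ge4}\,r^{-3}|\nabla_\omega u|^2+r^{-1}u^6 .
$$

Let $\mathbf T=du\otimes du-(\frac12g^{-1}(du,du)+\frac16u^6)g$, and let $J^X$
be the vector field dual to $\mathbf T(X,\cdot)$. If $X$ is future causal, then
$J^X$ has nonnegative flux through the slices and through the horizon. For
$X=f(r)\partial_r$,
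$$
\rho^2\dv J^X=f'\Delta u_r^2-
\partial_r\bigl(f\rho^2(\tfrac12g^{-1}(du,du)+\tfrac16u^6)\bigr),
$$
where the last $\partial_r$ acts only on the coefficients, not on $u$ or its
derivatives. For $\psi=\psi(r)$,
\begin{equation}\label{lag}
\rho^2\dv(\psi u\nabla u)=
\psi\bigl(\Delta u_r^2-z^{-1}(Yu)^2+|Du|^2+\rho^2u\,\Box_gu\bigr)+\psi'\Delta uu_r\,.
\end{equation}
Given $U(r)$ and $H(r)$, put $X=zU\partial_r$, $w=zU'$, $n=z\rho^2$, and
$$
J=J^X+\tfrac12w\,u\nabla u+\rho^{-2}Hu^2\partial_r\,.
$$
Adding the formulas above, and using primes for $r$ derivatives, we obtain
\begin{gather}
\rho^2\dv J=\cQ+\cE+\tfrac16(2nU'-n'U)u^6,\qquad
\cE=U(a/\varpi)'\,Yu\;u_\phi\,,\label{div}\\
\cQ=\frac{\Delta^2}\varpi\Bigl(\frac U\varpi\Bigr)'u_r^2
+\bigl(\tfrac12\Delta w'+2H\bigr)uu_r+H'u^2-\tfrac12z'U|Du|^2 .\notag
\end{gather}
If instead $\Box_gu=F$ and we drop $u^6$ from $\mathbf T$, the sextic term in
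\eqref{div} is replaced by $\rho^2F(Xu+\frac12wu)$.

Our weights are a variant of those used for linear axisymmetric waves by Stogin
\cite{St}; compare also \cite{MMTT}. We have
$z'=-2\varpi^{-3}(r^3-3r^2+a^2r+a^2)$. For $r>1$ the cubic is convex and is at
most $(r-1)(r^2-2r-1)$. Hence $z'$ has exactly one zero $r_0>r_+$. It is
simple, and $1+\sqrt2\le r_0\le3$. The function $rz$ decreases for $r\ge2r_0$,
because there
$$
\frac{(rz)'}z\le-1+\frac2{r-2}+\frac4{r^2+1}<0\,.
$$
Since $\Delta(rz)'=-1+6/r+O(r^{-2})$ is rational, we can fix $r_*\ge6$ beyond
which it decreases. Let $w_0=r_*z(r_*)$ and $y=\int_{r_0}^rdr/\Delta$. For a
small constant $\kappa>0$, define $U=\int_{r_0}^rw\,z^{-1}dr$ and $H$ by
$$
w=\begin{cases}w_0e^{\kappa y},&r\le r_0,\\ w_0,&r_0\le r\le r_*,\\
rz,&r\ge r_*,\end{cases}
\qquad
H=\begin{cases}\frac14\kappa w,&r<r_0,\\[2pt] -\frac14\Delta w',&r>r_0.\end{cases}
$$

\begin{lemma}\label{weights}
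The function $U/\varpi$ is bounded and has positive derivative, and
$2nU'-n'U\ge cr$. We have $\cQ=\cP-\frac14\kappa w_0u^2\delta_{r_0}$, where
$\cP$ is a nonnegative measure in $r$, and $\int\cQ\,dr\ge\frac12\int\cP\,dr$.
For compact $I\subset(r_+,\infty)$ and $0\le\delta\le\frac1{10}$,
\begin{multline}\label{coer}
\int_{I\cap\{|r-r_0|\ge\delta\}}\bigl(u^2+u_r^2+(r-r_0)^2|Du|^2\bigr)dr
+\int_4^\infty\frac{|Du|^2}r\,dr\\
\le C_I\int_{|r-r_0|\ge\delta}\cP\,dr\,.
\end{multline}
\end{lemma}

\begin{proof}
Near $r_+$ the weight $w$ vanishes like a positive power of $r-r_+$, and
$U'=r$ for $r\ge r_*$. So $U/\varpi$ is bounded. Its derivative has the sign of
$\varpi U'-2rU$, which is clearly positive for $r\le r_0$. On $(r_0,2r_0]$ the
function $U'=w_0/z$ increases strictly. Hence $U<(r-r_0)U'$ there, and $\varpi
U'-2rU>r(2r_0-r)U'\ge0$. For $r\ge2r_0$ the function $G=U'/r$ is nondecreasing,
and $(\varpi G-2U)'=\varpi G'\ge0$. This proves positivity everywhere.

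Next,
$$
n=\Bigl(1-\frac{2r}\varpi\Bigr)\Bigl(1-\frac{a^2\sin^2\theta}\varpi\Bigr)
$$
has $n'>0$ on $[r_+,\infty)$. Thus $2nU'-n'U=2\rho^2w+n'|U|\ge c$ for $r\le
r_0$. For $r>r_0$ we have $n'/n\le2/r$ and $U<\varpi U'/2r$. So
$n'U\le\frac54nU'$, and $2nU'-n'U\ge\frac34\rho^2w\ge cr$.

The coefficient $-\frac12z'U$ is nonnegative. It is comparable to $(r-r_0)^2$
on $I$, and to $r^{-1}$ for $r\ge4$. For $r<r_0$ the remaining terms of $\cQ$
equal
\begin{equation}\label{square}
\frac w\Delta\Bigl(\Delta u_r+\frac\kappa2u\Bigr)^2+\frac{2r\Delta^2|U|}{\varpi^3}\,u_r^2\,.
\end{equation}
For $r>r_0$ they equal $\Delta^2\varpi^{-1}(U/\varpi)'u_r^2+H'u^2$. There
$H'\ge0$, and $H$ has a positive jump at $r_*$. The only negative contribution
is the jump $-\frac14\kappa w_0$ of $H$ at $r_0$.

On bounded intervals to the right of $r_0$, the terms $u_r^2$ and $u(r_*)^2$
control $u^2$, with constants independent of $\kappa$. In particular the
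negative jump is absorbed if $\kappa$ is small. On compact subsets of
$(r_+,r_0)$, \eqref{square} controls $u^2+u_r^2$ pointwise. Integrating $\Delta
u_r+\frac\kappa2u$ from $r\approx2.3$ extends this control, in $L^2(dr)$, up to
$r_0-\delta$. This proves \eqref{coer}.
\end{proof}

\begin{lemma}\label{sym}
If $a\,\partial_\phi u=0$, then
$\ \sup_tE(t)+\iint b\,dx\,dt\le C\,E(0)$.
\end{lemma}

\begin{proof}
The field $Y$ is timelike for $r>r_+$ and null on the horizon, and $\rho^2\dv
J^Y=(a/\varpi)'\Delta u_ru_\phi=0$. So the fluxes of $J^Y$ through the slices
and the horizon are at most $CE(0)$. Since $g(Y,Y)=-z\rho^2$, the flux through
a slice controls $\int(\Delta/\varpi)(|\partial u|^2+u^6)\,dx$.

We claim that the fluxes of $J$ are also at most $CE(0)$. The fields
$Y\pm(\Delta/\varpi)\partial_r$ are null, so $CY\pm X$ is future causal for
large $C$. This handles $J^X$. The other two terms of $J$ have no flux through
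the horizon, where $w=H=0$. On a slice, their contribution from $r\ge r_0$ is
bounded by Hardy's inequality. Their contribution from $r\le r_0$ is at most
$$
C\iint\bigl(\Delta|\partial u|^2+w\,u^2/\Delta\bigr)\,dr\,d\omega\,.
$$
Here $dr/\Delta=dy$ and $w=w_0e^{\kappa y}$, while $u^2\le
2u(r_0)^2+C|y|\int_{r_+}^{r_0}\Delta|\partial u|^2dr$. The claim follows.

Now integrate \eqref{div}, in which $\cE=0$. By Lemma \ref{weights}, we control
$\iint r^{-1}u^6\,dx\,dt$ and the integral in $t,\omega$ of the left side of
\eqref{coer}, with $\delta=0$. By \eqref{lag} we then control $Yu$, and hence
$\partial u$, in $L^2_{t,x}$ for $r$ in any compact subset of
$(r_+,\infty)\setminus\{r_0\}$.

Finally we use the red-shift vector field of Dafermos and Rodnianski
\cite[Theorem 7.1]{DR}; see also \cite{DRS}. This is a stationary future
timelike field $X_0$, smooth up to the horizon, for which the quadratic part of
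$\dv J^{X_0}$ is at least $c|\partial u|^2$ near $r_+$. Cut it off to $r<2.3$.
The cutoff errors and the sextic term have already been bounded, and the
horizon flux has a good sign. We therefore control the energy near $r_+$, as
well as $\iint|\partial u|^2$ there. Since $|\nabla_\omega u|\le|Du|$ when
$au_\phi=0$, the proof is complete.
\end{proof}

Without symmetry the term $\cE$ has no sign, and near $r_0$ it is not
controlled by $\cP$. For small $a$ we treat low and high azimuthal modes with
different multipliers. The multiplier is then nonlocal, but the nonlocal part
is small enough to be estimated by an a priori Strichartz bound.

\begin{lemma}\label{slow}
For each $A$ there is an $A_1$ with the following property. Given $K$ and
$\eta>0$, there is an $\varepsilon>0$ such that if $|a|\le\varepsilon$,
$\|u[0]\|_\cH\le A$ and $\|u\|_{S([0,T])}\le K$, then $E(t)\le A_1$ on $[0,T]$.
Moreover $b=b'+b''$, where $b',b''\ge0$, the function $b''$ is supported in
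$r<4$, and
$$
\int_0^T\!\!\int b'\,dx\,dt\le A_1\,,\qquad
\int_{j-1}^{j+1}\!\!\int b''\,dx\,dt\le\eta+\gamma_j\quad(2\le j\le T-2)
$$
for some $\gamma_j\ge0$ with $\sum_j\gamma_j^6\le A_1$.
\end{lemma}

\begin{proof}
Put $s=r-r_0$. We shall choose a small $\delta\le\frac1{20}$, then a large
$\Lambda$, and finally $\varepsilon$. All constants may depend on $A$, and any
dependence on $K$ or $\delta$ is displayed. Write $u=u^\flat+u^\sharp$, where
$u^\flat$ is the projection onto the modes $e^{im\phi}$ with $|m|\le\Lambda$.
This projection commutes with $\Box_g$. So if $v$ is any of
$u,u^\flat,u^\sharp$, then $\|\Box_gv\|_{L^1_tL^2_x}\le K^5$. By \eqref{led}
and Duhamel's principle, for small $|a|$ we have on $[0,T]$
\begin{equation}\label{apriori}
\begin{gathered}
\sup_t\|v[t]\|_\cH+\|r^{-2}v\|_{L^2_{t,x}}\le C(K)\,,\\
\|r^{-1}\partial v\|_{L^2_{t,x}(|s|\ge\delta)}\le C(K,\delta)\,.
\end{gathered}
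\end{equation}
In particular the integral of $|\cE(v)|$ over $|s|\ge\delta$ is at most
$C(K,\delta)|a|$. Here and below, integrals of $\cE$, $\cP$ and $\cQ$ are taken
with respect to $dt\,dr\,d\omega$.

Replace $Y$ by a field $\partial_t+\psi(r)(a/\varpi)\partial_\phi$, where
$\psi=1$ for $r\le2.2$ and $\psi=0$ for $r\ge2.3$. For small $a$ it has the
causal properties of $Y$ used above. The divergence of its current is
$O(|a||\partial u|^2)$ and is supported in $r\le2.3$. By \eqref{apriori} its
fluxes are at most $C+C(K,\delta)|a|\le C$, and as before so are those of $J$.
The quadratic forms in \eqref{div} are invariant under rotation in $\phi$, so
\begin{equation}\label{split}
\int(\cQ+\cE)(u^\flat)+\int(\cQ+\cE)(u^\sharp)+c\iint r^{-1}u^6\,dx\,dt\le C\,.
\end{equation}

Consider $u^\flat$. By \eqref{lag} with $\psi$ a cutoff times $s^2$, together
with \eqref{coer} and \eqref{apriori},
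$$
\|s\,Yu^\flat\|^2_{L^2(|s|\le\delta)}\le C\int\cP(u^\flat)+C(K)\,.
$$
Also $\|\partial_\phi u^\flat\|_{L^2(|s|\le\delta)}\le\Lambda C(K)$, and
$U=O(s)$. Once $|a|$ is small in terms of $K,\delta,\Lambda$, it follows that
\begin{equation}\label{low}
\int(\cQ+\cE)(u^\flat)\ge\frac14\int\cP(u^\flat)-1\,.
\end{equation}

Next consider $u^\sharp$. Let $\beta_\delta$ be a cutoff at scale $\delta$,
nonincreasing in $|s|$, equal to $1$ for $|s|\le\delta$ and to $0$ for
$|s|\ge2\delta$. The form $\cQ+\cE$ is linear in $(U,H)$, so we may split it
according to $1=\beta_\delta+(1-\beta_\delta)$.

For the pair $\beta_\delta(U,H)$ we apply the linear version of \eqref{div} to
$u^\sharp$. The corresponding $X$ is $O(\delta)$, and the corresponding $w$ is
$O(1)$. Both are supported in $|s|\le2\delta$, where
$\|u^\sharp(t)\|_{L^2}\le C(K)\delta^{1/3}$ by H\"older's and Sobolev's
inequalities. The $H$ term has no flux through the slices, because $t=t_B$
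there. Thus the boundary and forcing terms are at most $C(K)\delta^{1/3}$, and
hence so is the absolute value of the integral of this part of the form.

For the pair $(1-\beta_\delta)(U,H)$, the form vanishes for $|s|\le\delta$ and
equals $\cP+\cE$ for $|s|\ge2\delta$. In between, the coefficients of $u_r^2$
and $|Du|^2$ are nonnegative, since $(1-\beta_\delta)U/\varpi$ is nondecreasing
and has the sign of $s$. The other terms there are at most
$$
C(\delta)\bigl(|u^\sharp||\partial u^\sharp|+|u^\sharp|^2+|a||\partial u^\sharp|^2\bigr),
$$
and $\|u^\sharp\|_{L^2(S^2)}\le\Lambda^{-1}\|\partial_\phi
u^\sharp\|_{L^2(S^2)}$. Altogether,
\begin{equation}\label{high}
\int(\cQ+\cE)(u^\sharp)\ge\int_{|s|\ge2\delta}\cP(u^\sharp)
-C(K)\delta^{1/3}-C(K,\delta)\bigl(\Lambda^{-1}+|a|\bigr).
\end{equation}

Choose the parameters so that these errors are at most $1$. Then
\eqref{split}--\eqref{high} give
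$$
\int_{|s|\ge2\delta}\cP(u)+\iint r^{-1}u^6\,dx\,dt\le C\,.
$$
We now use \eqref{coer}, \eqref{lag} and the red-shift field as in Lemma
\ref{sym}. This gives $E(t)\le C$, and $\iint|\partial u|^2\le C$ over
$\frac18\le|s|\le\frac14$. It also gives $\iint b'\le C$, where
$b''=\one_{|s|<2\delta}|x\cdot\nabla_xu|^2$ and $b'=b-b''$. For the angular
term we have used $|\nabla_\omega u|\le|Du|+|a||u_t|$ and \eqref{apriori}.

It remains to estimate $b''$. The numbers
$$
m_j=\int_{j-2}^{j+2}\!\int_{|s|\le1/4}
\bigl(\one_{|s|\ge2\delta}\,u_r^2+\one_{|s|\ge1/8}|\partial u|^2+u^6\bigr)\,dx\,dt
$$
satisfy $\sum m_j\le C$. Apply \eqref{div} to $u$ with the pair
$(\beta_{1/8}U,0)$, and integrate against a time cutoff supported in
$[j-2,j+2]$ and equal to $1$ on $[j-1,j+1]$. The $t$ component of the current
is $O((|s||u_r|+|u|)|\partial u|)$. Its divergence is at least
$$
c\,\one_{|s|\le1/8}\,u_r^2-C\bigl(\one_{|s|\ge1/8}|\partial u|^2
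+|u||u_r|+u^6+|a||\partial u|^2\bigr).
$$
Using $E(t)\le C$ and H\"older's inequality, we obtain
$$
\int_{j-1}^{j+1}\!\!\int b''\,dx\,dt\le C\bigl(\delta+|a|+m_j^{1/6}\bigr).
$$
This is the desired bound, provided $\delta$ and $\varepsilon$ were also taken
small in terms of $\eta$.
\end{proof}

\section{Global Strichartz estimates for the quintic equation}

We now prove Theorem \ref{main}. We use the large data form of \eqref{loc},
which is Theorem \ref{local} below. It states that if $h$ lies in a bounded set,
$|I|\le2$, $t_0\in I$ and $\|u[t_0]\|_{H^1\times L^2}\le A$, then
$\Box_hu=u^5$ has a solution on $I$, and
\begin{equation}\label{nloc}
\|u\|_{S(I)}+\sup_I\|u[t]\|_{H^1\times L^2}\le C(A)\,\|u[t_0]\|_{H^1\times L^2}\,.
\end{equation}
In particular, smooth data of bounded support give global smooth solutions of
\eqref{nlw}.

We divide space-time into cells whose size is comparable to $r$. The near
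cells, and their enlargements, are
$$
Q=[j,j+1]\times\{r_+<r<R_0\},\qquad Q^*=[j-1,j+1]\times\{r_+<r<2R_0\}.
$$
For $R=2^kR_0$, $k\ge0$, the far cells and their enlargements are
$$
Q=\bigl[\tfrac{jR}{16},\tfrac{(j+1)R}{16}\bigr]\times\{R\le r<2R\},\qquad
Q^*=\bigl[\tfrac{(j-1)R}{16},\tfrac{(j+1)R}{16}\bigr]\times\{\tfrac R2<r<4R\}.
$$
Here $j\ge0$, and all sets are intersected with $\{0\le t\le T\}$. The sets
$Q^*$ have bounded overlap.

\begin{lemma}\label{glue}
For each $A$ there is a $b_0>0$ with the following property. Let $u$ be a
smooth solution of \eqref{nlw} with data of bounded support, and suppose that
$\|u[t]\|_\cH\le A$ on $[0,T]$. If $\iint_{Q^*}b>b_0$ for at most $N_0$ cells,
then $\|u\|_{S([0,T])}\le C(A,N_0)$. The constants are independent of $T$, and
are uniform for $a$ near $0$.
\end{lemma}

\begin{proof}
On a far cell, replace $u$ by $R^{1/2}u(Rt,Rx)$. This preserves the form of the
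equation, the energy, the norms in $S$ and $L^6_x$, and the integral of the
last two terms of $b$. The rescaled metrics are close to the Minkowski metric
on $\frac14<r<8$, and they extend to a bounded set of metrics on $\R^{1+3}$. On
any cell, cut off the data at the initial time of $Q^*$ to a slightly larger
shell. By finite propagation speed and \eqref{nloc},
$$
\|u\|_{S(Q^*)}\le C(A)\,e_Q\,,
$$
where $e_Q^2$ is the integral of $|\partial u|^2+r^{-2}u^2$ over that shell at
that time.

Call a cell bad if $j=0$ or $\iint_{Q^*}b>b_0$, and good otherwise. By Hardy's
inequality, $e_Q\le CA$ for every cell, and $\sum e_Q^2\le CA^2$ over the cells
with $j=0$. Hence
\begin{equation}\label{bad}
\|\one_{\rm bad}\,u^5\|_{L^1_tL^2_x}\le\sum_{Q\ \rm bad}\|u\|^5_{S(Q)}\le C(A)(1+N_0)\,.
\end{equation}

On a good cell we apply Lemma \ref{one} and \eqref{sob}. We use $x\cdot\nabla_x$
on near cells, and the rotation fields on far cells, each cut off outside the
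relevant shell. For $\delta\le\frac1{16}$ the set $B^-$ lies in the rescaled
$Q^*$. This includes the near cells, because the causal past of a subset of
$r>r_+$ does not meet $r<r_+$. We get
$$
\sup_t\|\one_Qu(t)\|_{L^6}^3\le C(A)\bigl(\delta^{1/2}+\delta^{-1/2}(b_0^{1/2}+b_0^{1/6})\bigr).
$$
At each time, the squares of the $L^6$ norms of $u$ on the dyadic shells sum to
at most $CA^2$. So, given $\eta>0$, we can choose $\delta$ and then $b_0$ so
that $\|\one_{\rm good}\,u\|_{L^\infty_tL^6_x}\le\eta$.

By \eqref{bad}, we can split $[0,T]$ into at most $C(A)(1+N_0)$ intervals $I$,
on each of which $\|\one_{\rm bad}u^5\|_{L^1_tL^2_x}\le1$. Since
$\|f^5\|_2\le\|f\|_6\|f\|_{12}^4$, Theorem \ref{linear} gives
$$
\|u\|_{L^4_tL^{12}_x(I')}\le C\bigl(A+1+\eta\,\|u\|^4_{L^4_tL^{12}_x(I')}\bigr)
$$
for every subinterval $I'\subset I$. Fix $\eta$ small in terms of $A$ alone. By
continuity, $\|u\|_{L^4_tL^{12}_x(I)}\le2C(A+1)$. Interpolating with
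$L^\infty_tL^6_x$ and summing over $I$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
First let the data be smooth and of bounded support. If they are independent of
$\phi$, then so is $u$, and Lemmas \ref{sym} and \ref{glue} give $\|u\|_S\le
C(A,a)$.

For case (i), take $A_1$ from Lemma \ref{slow}, and let $b_0$ be given by Lemma
\ref{glue} for the energy bound $A_1$. Put $\eta=b_0/3$. Whenever the
conclusion of Lemma \ref{slow} holds, the number of cells with
$\iint_{Q^*}b>b_0$ is at most
$$
N_0=CA_1/b_0+A_1(3/b_0)^6+5\,.
$$
This number depends only on $A$. Let $K$ be twice the resulting bound in Lemma
\ref{glue}, and take $\varepsilon_1$ from Lemma \ref{slow}. Then
$\|u\|_{S([0,T])}\le K$ implies $\|u\|_{S([0,T])}\le K/2$. By continuity in
$T$, $\|u\|_S\le K$.

Suppose now that $v$ is a solution with $\|v\|_S\le K$. Split $\R_+$ into
$C(K)$ intervals on which this norm is small. On each of them, Theorem
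\ref{linear} and the bound
$$
\|u^5-v^5\|_{L^1_tL^2_x}\le C\bigl(\|u\|_S+\|v\|_S\bigr)^4\|u-v\|_S
$$
allow a contraction argument for $u-v$. It follows that data within a distance
$c(K)$ of $v[0]$ give a unique global solution, with $\|u-v\|_S\le
C(K)\|u[0]-v[0]\|_\cH$. By density this gives a global solution with a uniform
bound in $S$ for all data in (i), and for all data in (ii) once $\varepsilon_2$
is small. Since $u^5\in L^1_tL^2_x$, \eqref{bound} follows from Theorem
\ref{linear}.

It remains to prove scattering. With $\chi_0$ as in Section 2, \eqref{led} and
Duhamel's principle show that $\Box_{\tilde g}((1-\chi_0)u)=F_1+F_2$, with
$F_1,F_2$ as in \eqref{far}. Their norms over $[s,\infty)$ tend to zero as
$s\to\infty$. The wave group of $\tilde g$ is bounded in both time directions,
because $\partial_t$ is a uniformly timelike Killing field for $\tilde g$. By
\eqref{far}, the solutions of $\Box_{\tilde g}v=0$ with the same data as
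$(1-\chi_0)u$ at time $s$ converge, as $s\to\infty$, to a solution $u_+$.
Moreover $\|((1-\chi_0)u-u_+)[t]\|_\cH\to0$.

We must still show that $\chi_0u[t]\to0$. For large $s$, Theorem \ref{linear}
lets us approximate $u$ in $L^\infty([s,\infty);\cH)$, as closely as we wish,
by a solution of $\Box_gv=0$ with smooth data of bounded support at time $s$.
Apply \eqref{led} to $v$, $\partial_tv$ and $\partial_\phi v$, and use
\eqref{lag} to estimate $\partial_\theta v$. This shows that $\chi_0v\in
N([s,\infty))$. So $\chi_0v[t]\to0$ by Lemma \ref{sum}, which completes the
proof.
\end{proof}

\section{Energy bounds imply local Strichartz bounds}

In this section we prove \eqref{nloc}. For product metrics on compact manifolds
such a bound follows from the work of Laurent \cite{L}; see also \cite{LT} for
metrics close to the flat one. We need general metrics with uniform constants,
so we give a proof. It uses the concentration argument of Bourgain \cite{Bo},
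and the following theorem of Bahouri and G\'erard \cite{BG}: solutions of $\Box
u=u^5$ on Minkowski space with $\|u[0]\|_{\dot H^1\times L^2}\le A$ satisfy
\begin{equation}\label{BG}
\|u\|_{S(\R)}\le C(A)\,.
\end{equation}
The other ingredient is a version of the light cone estimate of Grillakis
\cite{G}.

\begin{lemma}\label{cone}
Let $h$ lie in a bounded set, and let $I=[t_0,t_1]$ be sufficiently short. Let
$u$ be a smooth solution of $\Box_hu=u^5$ with
$\|u\|_{S(I)}+\sup_I\|u[t]\|_{H^1\times L^2}\le K$. Let $v_s$ solve
$\Box_hv_s=0$ with $v_s[s]=u[s]$. Then for $t_0\le s<t\le t_1$,
$$
|v_s(t,x)-v_{t_0}(t,x)|\le C(K)
\Bigl(1+\Bigl(\int_{t_0}^s\frac{d\sigma}{(t-\sigma)^4}\Bigr)^{1/6}\Bigr).
$$
\end{lemma}

Granting this for the moment, we prove the local estimate.

\begin{theorem}\label{local}
Let $h$ lie in a bounded set, let $|I|\le2$ and $t_0\in I$, and suppose that
$\|u[t_0]\|_{H^1\times L^2}\le A$. Then $\Box_hu=u^5$ has a unique solution
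with $u[\,\cdot\,]\in C(I;H^1\times L^2)$ and $u\in S(I)$. It satisfies
\eqref{nloc}, and it is smooth if the data are smooth and compactly supported.
\end{theorem}

\begin{proof}
By \eqref{loc} the usual local theory holds. Small data satisfy \eqref{nloc},
and a solution continues, keeps its regularity and depends continuously on the
data for as long as its $S$ norm is finite. The energy inequality bounds
$\|u[t]\|_{H^1\times L^2}$ in terms of $A$. It therefore suffices to find an
integer $N_1(A)$ such that smooth solutions satisfy $\|u\|_{S(I)}^5<N_1$ on all
sufficiently short intervals.

Suppose that this fails for some $N_1$. Then there are metrics $h_n$, solutions
$u_n$ and intervals $I_n$, with $|I_n|\to0$ and $\|u_n\|^5_{S(I_n)}=N_1$. We
shall show that $N_1\le C$. The constants $c,C$ below depend only on $A$ and
the set of metrics.

{\it Concentration.} Split $I_n$ into $N_1$ intervals $I'$ with
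$\|u_n\|_{S(I')}=1$. On each, \eqref{loc} gives
$\|u_n\|_{L^4_tL^{12}_x(I')}\le C$. Let $P_\ell$ be a standard spatial
mollifier at scale $\ell$. Since $\|P_\ell u_n\|_{S(I')}\le
C(|I'|/\ell)^{1/5}$, we can take $\ell=C|I'|$ so that this norm is at most
$\frac12$. By interpolation, $\|(1-P_\ell)u_n(t)\|_6\ge c$ for some $t\in I'$.

Next we use the inequality
$$
\|(1-P_\ell)f\|_6\le C\|\nabla f\|_2^{1/3}
\Bigl(\,\sup_{x,\ \lambda\le\ell}\lambda^{-1}\|f\|_{L^2(B(x,\lambda))}\Bigr)^{2/3}.
$$
To prove it, bound $|f-P_\lambda f|$ by $C\lambda$ times the maximal function
of $\nabla f$, bound $P_\lambda f$ by H\"older's inequality, and optimize over
$\lambda\le\ell$ at each point. It yields a ball $B$ of radius $\lambda\le
C|I'|$ with $\|u_n(t)\|_{L^2(B)}\ge c\lambda$. As $\|\partial_tu_n\|_2\le C$,
half of this lower bound persists on a subinterval of $I'$ of length
$c\lambda$. We thus obtain $N_1$ cylinders $Q_n^j$, with centers $z_n^j$, radii
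$\lambda_n^j\to0$ and nonoverlapping time intervals, such that
\begin{equation}\label{conc}
\|u_n\|_{L^2(Q^j_n)}\ge c\,(\lambda_n^j)^{3/2}.
\end{equation}
After passing to a subsequence, each of the quantities
$$
\lambda_n^i/\lambda_n^j+\lambda_n^j/\lambda_n^i+|z_n^i-z_n^j|/\lambda_n^j
$$
either is bounded or tends to infinity. Boundedness is an equivalence relation
on the indices.

{\it The size of a class.} Choose a representative $(z_n,\lambda_n)$ of a
class, and consider $\lambda_n^{1/2}u_n(z_n+\lambda_n\,\cdot\,)$. Along a
subsequence, the rescaled metrics converge to a constant metric and the
rescaled intervals converge to an interval $I_\infty$. The rescaled solutions
converge weakly in $S$, and strongly in $C_tL^q_x$ on compact sets for $q<6$,
to a solution $u_\infty\in S(I_\infty)$ of the quintic equation with energy at
most $C$. A bounded linear change of variables that preserves the foliation
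turns the limit metric into the Minkowski metric. So \eqref{BG} gives
$\|u_\infty\|_{S(I_\infty)}\le C$. By \eqref{conc} and H\"older's inequality,
each cylinder in the class gives a time interval on which $\|u_\infty\|_S\ge
c$, and these intervals do not overlap. Hence the class has at most $C$
members.

{\it The number of classes.} Let $v_n$ solve $\Box_{h_n}v_n=0$, with the same
data as $u_n$ at the left endpoint of $I_n$. Let $v_\infty$ be its limit under
the same rescaling. For $s$ in the interior of $I_\infty$, let $v_{\infty,s}$
be the free wave with data $u_\infty[s]$ at time $s$. Rescaling Lemma
\ref{cone} and letting $n\to\infty$, we get for $t>s$
$$
|v_{\infty,s}(t,x)-v_\infty(t,x)|\le C(A,N_1)
\Bigl(\int_{\inf I_\infty}^s\frac{d\sigma}{(t-\sigma)^4}\Bigr)^{1/6}.
$$
The right side tends to zero as $s$ decreases to $\inf I_\infty$, whether or
not this endpoint is finite. Therefore $u_\infty-v_\infty$ is the Duhamel
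integral of $u_\infty^5$ starting from $\inf I_\infty$.

If $\|v_\infty\|_{S(I_\infty)}$ is small, a continuity argument now gives
$\|u_\infty\|_S\le2\|v_\infty\|_S$. Since $\|u_\infty\|_S\ge c$, we conclude in
all cases that $\|v_\infty\|_S\ge c$. Interpolation with the $L^4_tL^{12}_x$
bound gives $\|v_\infty\|_{L^8(I_\infty\times\R^3)}\ge c$.

Choose, for each class, a compact set carrying half of $\iint v_\infty^8$. For
two distinct classes, the images of these sets in the original variables are
eventually disjoint, or else the measure of one is negligible compared with
that of the other. In the second case we delete the smaller set from the
larger, which does not affect weak limits. The $L^8_{t,x}$ norm is invariant
under the rescaling. So weak lower semicontinuity and \eqref{loc} give
$$
\sum_{\rm classes}\|v_\infty\|_{L^8}^8\le
2\liminf_n\|v_n\|^8_{L^8(I_n\times\R^3)}\le C\,.
$$
There are thus at most $C$ classes, and $N_1\le C$.
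\end{proof}

\begin{proof}[Proof of Lemma \ref{cone}]
For $t>s$, the function $v_s-v_{t_0}$ is the forward solution with source
$F=\one_{[t_0,s]}u^5$. Let $\Gamma$ be the backward light cone of $(t,x)$ in
$I\times\R^3$, let $dS$ be its Euclidean surface measure, and let $\Gamma^-$ be
its interior. On short time intervals, Hadamard's construction
\cite[Chapter 4]{F} expresses the forward fundamental solution as a smooth
multiple of the Leray measure on $\Gamma$ plus a bounded function on
$\Gamma^-$. The bounds depend only on finitely many derivatives of $h$. Hence,
writing $\sigma$ for the time variable on $\Gamma$,
$$
|v_s(t,x)-v_{t_0}(t,x)|\le C\int_\Gamma\frac{|F|}{t-\sigma}\,dS
+C\iint_{\Gamma^-}|F|\,.
$$
The second term is at most $C(K)$.

The unit normal field $\nu$ of the slices is uniformly transverse to $\Gamma$.
The divergence theorem applied to $u^6\nu$ on $\Gamma^-$ gives
$$
\int_\Gamma u^6\,dS\le C\int u(t_0)^6\,dx
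+C\iint\bigl(|u|^5|\partial u|+u^6\bigr)\,dx\,dt\le C(K)\,.
$$
The section of $\Gamma$ at time $\sigma$ has area $O((t-\sigma)^2)$. H\"older's
inequality with exponents $\frac65$ and $6$ now bounds the first term as
claimed.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BG} H. Bahouri, P. G\'erard:
{\em High frequency approximation of solutions to critical nonlinear wave
equations}, Amer. J. Math. {\bf 121} (1999), 131--175.

\bibitem{BS} H. Bahouri, J. Shatah:
{\em Decay estimates for the critical semilinear wave equation},
Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 15} (1998), 783--789.

\bibitem{BlS} P. Blue, A. Soffer:
{\em A space-time integral estimate for a large data semi-linear wave equation
on the Schwarzschild manifold}, Lett. Math. Phys. {\bf 81} (2007), 227--238.

\bibitem{Bo} J. Bourgain:
{\em Global wellposedness of defocusing critical nonlinear Schr\"odinger
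equation in the radial case}, J. Amer. Math. Soc. {\bf 12} (1999), 145--171.

\bibitem{Bu} N. Burq:
{\em Global Strichartz estimates for nontrapping geometries: about an article
by H. Smith and C. Sogge}, Comm. Partial Differential Equations {\bf 28}
(2003), 1675--1683.

\bibitem{DR} M. Dafermos, I. Rodnianski:
{\em Lectures on black holes and linear waves}, in Evolution Equations,
Clay Math. Proc. {\bf 17}, Amer. Math. Soc., 2013, 97--205.

\bibitem{DRS} M. Dafermos, I. Rodnianski, Y. Shlapentokh-Rothman:
{\em Decay for solutions of the wave equation on Kerr exterior spacetimes III:
the full subextremal case $|a|<M$}, Ann. of Math. {\bf 183} (2016), 787--913.

\bibitem{F} F. G. Friedlander:
{\em The Wave Equation on a Curved Space-Time}, Cambridge Univ. Press, 1975.

\bibitem{G} M. Grillakis:
{\em Regularity and asymptotic behavior of the wave equation with a critical
nonlinearity}, Ann. of Math. {\bf 132} (1990), 485--509.

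\bibitem{LL} D. Lafontaine, C. Laurent:
{\em On scattering and profile decomposition for critical nonlinear waves
outside weakly trapping obstacles}, arXiv:2604.15947.

\bibitem{L} C. Laurent:
{\em On stabilization and control for the critical Klein--Gordon equation on a
3-D compact manifold}, J. Funct. Anal. {\bf 260} (2011), 1304--1368.

\bibitem{LT} S.-Z. Looi, M. Tohaneanu:
{\em Scattering for critical wave equations with variable coefficients},
Proc. Edinb. Math. Soc. {\bf 64} (2021), 298--316.

\bibitem{MMTT} J. Marzuola, J. Metcalfe, D. Tataru, M. Tohaneanu:
{\em Strichartz estimates on Schwarzschild black hole backgrounds},
Comm. Math. Phys. {\bf 293} (2010), 37--83.

\bibitem{MT} J. Metcalfe, D. Tataru:
{\em Global parametrices and dispersive estimates for variable coefficient wave
equations}, Math. Ann. {\bf 353} (2012), 1183--1237.

\bibitem{MSS} G. Mockenhaupt, A. Seeger, C. D. Sogge:
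{\em Local smoothing of Fourier integral operators and Carleson--Sj\"olin
estimates}, J. Amer. Math. Soc. {\bf 6} (1993), 65--130.

\bibitem{ShS} J. Shatah, M. Struwe:
{\em Well-posedness in the energy space for semilinear wave equations with
critical growth}, Internat. Math. Res. Notices (1994), 303--309.

\bibitem{SS} H. F. Smith, C. D. Sogge:
{\em Global Strichartz estimates for nontrapping perturbations of the
Laplacian}, Comm. Partial Differential Equations {\bf 25} (2000), 2171--2183.

\bibitem{St} J. Stogin:
{\em Nonlinear wave dynamics in black hole spacetimes},
Thesis, Princeton University, 2017.

\bibitem{Ta} D. Tataru:
{\em Strichartz estimates for second order hyperbolic operators with nonsmooth
coefficients II}, Amer. J. Math. {\bf 123} (2001), 385--423.

\bibitem{TT} D. Tataru, M. Tohaneanu:
{\em A local energy estimate on Kerr black hole backgrounds},
Int. Math. Res. Not. (2011), 248--292.

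\bibitem{To} M. Tohaneanu:
{\em Strichartz estimates on Kerr black hole backgrounds},
Trans. Amer. Math. Soc. {\bf 364} (2012), 689--702.

\end{thebibliography}
\end{document}
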